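\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\G}{\mathfrak G}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\partial}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\bx}{\mathbin{\square}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
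\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A Kontsevich formula for vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an explicit $L_\infty$ quasi-isomorphism from the variational
polyvector fields, equipped with explicit higher brackets, to the chiral
cochains of an algebra of differential polynomials. It gives a formula for all
vertex algebra deformations of this algebra and for the differential computing
their cohomology. Up to scaling, the higher brackets are the only nontrivial
universal deformation of the variational Schouten bracket.
\end{abstract}
\keywords{Chiral operad, deformation quantization, $\Gamma$-density,
odd graph complex.}

\maketitle

\section{Introduction}\label{sec:1}

The cohomology of vertex algebras was defined in \cite{BDSHK19} by means of the
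chiral operad of Beilinson and Drinfeld \cite{BD04}. To a module $V$ over
$\mb C[\dd]$ this operad attaches a Lie superalgebra of chiral cochains
$$
\h=\bigoplus_{m\ge0}\h^m\,,\qquad \h^m=W^{\mathrm{ch}}_{m-1}(\Pi V)\,.
$$
A vertex algebra structure on $V$ is an element $X\in\h^2$ with $[X,X]=0$, and
its cohomology is that of $\ad X$. The main way to compute it is to pass to the
classical limit. The comparison of the chiral and classical operads in
\cite{BDSHK20}, together with \cite{BDSHKV21}, yields a spectral sequence that
starts from variational Poisson cohomology \cite{BDSK21}. This leaves two
questions. What are the higher differentials? Which Poisson vertex algebras are
classical limits of vertex algebras?

Both questions concern a single differential graded Lie algebra. Let $V$ be an
algebra of differential polynomials, and let $X_0\in\h^2$ be its commutative
vertex algebra structure. The cohomology of $(\h,\ad X_0)$ is the space $\g$ of
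variational polyvector fields, with the variational Schouten bracket $\ell_2$.
For an ordinary polynomial algebra, Kontsevich \cite{Kon03} gave an explicit
$L_\infty$ quasi-isomorphism from polyvector fields to Hochschild cochains, and
thereby a formula for all star products. The chiral quantization problem was
posed in \cite[Sec.\ 0.9]{BD04}, and Tamarkin \cite{Tam02} conjectured a chiral
formality theorem. An order by order obstruction theory was developed in
\cite{BN26}. Recently Khan \cite{Kh26} showed that $\h$ is not formal, by
exhibiting a Poisson vertex algebra that cannot be quantized to fourth order.

Our main result is the statement that replaces formality
(Theorem \ref{thm:main}). We write down brackets $\ell_4,\ell_6,\dots$ which,
together with $\ell_2$, make $\g$ an $L_\infty$-algebra, and we write down an
$L_\infty$ quasi-isomorphism $(U_n)_{n\ge1}$ from it to $(\h,\ad X_0)$. All these
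maps are sums over graphs, with weights given by convergent integrals. It follows
that the vertex algebra deformations of $V$ are, up to isomorphism, exactly
\begin{equation}\label{eq:X}
X(\pi)=X_0+\sum_{n\ge1}\frac1{n!}\,U_n(\pi,\dots,\pi)\,,
\end{equation}
where the variational bivector $\pi$ solves the \emph{master equation}
\begin{equation}\label{eq:master}
Q(\pi):=\frac12\,\ell_2(\pi,\pi)+\frac1{4!}\,\ell_4(\pi,\pi,\pi,\pi)
+\frac1{6!}\,\ell_6(\pi,\dots,\pi)+\cdots=0\,.
\end{equation}
The cohomology of $X(\pi)$ is computed on $\g$ by the differential
\begin{equation}\label{eq:dpi}
d_\pi=\ell_2(\pi,\cdot\,)+\frac1{3!}\,\ell_4(\pi,\pi,\pi,\cdot\,)+\cdots\,.
\end{equation}
This answers both questions (Corollary \ref{cor:formal}). For freely generated
filtered vertex algebras, such as the universal $W$-algebras, the series
terminate and no formal parameter is needed (Corollary \ref{cor:free}).

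The construction rests on one observation. Kontsevich's formula cannot be
applied to a loop space as it stands, because each cycle of a graph produces a
divergent sum over Fourier modes. We let the mode of momentum $x$ propagate only
along segments of slope $x$. Stokes' formula still applies, and now every
momentum integral has compact support. Moreover, the momenta obey Kirchhoff's
laws, with the horizontal coordinates of the vertices as potentials. This forces
the integrals to be polynomial in the external momenta, which is the locality
required of a vertex algebra.

Our second result shows that the brackets $\ell_n$ do not depend, up to
equivalence, on the way they were found. The complex of all graph operations on
$\g$ of loop order at least two has the cohomology of Kontsevich's odd graph
complex (Theorem \ref{thm:graph}). The theta graph spans its degree one part.
Hence the variational Schouten bracket has, up to scaling, exactly one nontrivial
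universal deformation, namely ours (Theorem \ref{thm:unique}). The degree zero
part vanishes, so there is no chiral counterpart of the action of the
Grothendieck--Teichm\"uller group on polyvector fields.

The configuration spaces and the Stokes argument are those of \cite{Kon03}.
Shoikhet \cite{Sho08} discovered that a change of the angle form produces higher
brackets on polyvector fields; see also \cite{Mer08}. Theorem \ref{thm:graph}
parallels Willwacher's theorem on oriented graph complexes \cite{Wil15}, and we
use the usual filtration by non-bivalent vertices. Higher brackets indexed by
Laman graphs occur as anomalies of holomorphic-topological field theories
\cite{BGKWY22,GKW24,WW24}, and their topological factor was related to the odd
graph complex in \cite{BH25}. Khan and Zeng \cite{KZ25} proposed to quantize
Poisson vertex algebras by such a theory on a half-space; see also \cite{GWB26}.
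We know of no earlier comparison of such brackets with the chiral complex to all
orders. Our proofs use no field theory.

We work over $\mb C$, with finitely many generators, all of them even.

\section{Chiral cochains}\label{sec:2}

This section collects what we need from \cite{BDSHK19,BDSHK20,BDSHKV21,BDSK21}.

\subsection{The Lie superalgebra $\h$}

Let $V=\mb C[u_i^{(k)}\mid 1\le i\le r,\ k\ge0]$, with
$\dd u_i^{(k)}=u_i^{(k+1)}$. Put $z_{ij}=z_i-z_j$ and
$\mc O_m^{\star T}=\mb C[z_{ij}^{\pm1}]_{1\le i<j\le m}$, which is $\mb C$ for
$m\le1$. An $m$-ary \emph{chiral operation} is a linear map
$$
X\colon V^{\otimes m}\otimes\mc O_m^{\star T}\to
V_m:=V[\la_1,\dots,\la_m]/\langle\dd+\la_1+\dots+\la_m\rangle
$$
such that
\begin{equation}\label{eq:sesq}
\begin{aligned}
X_\la(a\otimes\dd_{z_j}f)&=X_\la((\dd_j+\la_j)a\otimes f)\,,\\
X_\la(a\otimes z_{ij}f)&=(\dd_{\la_j}-\dd_{\la_i})X_\la(a\otimes f)\,.
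\end{aligned}
\end{equation}
Here $a=a_1\otimes\dots\otimes a_m$, and $\dd_j$ is $\dd$ acting on $a_j$.

Let $X$ have arity $l$ and $Y$ arity $m-l+1$. Any element of
$\mc O_m^{\star T}$ can be written as $f_0f_1$, where $f_0\in\mc O_l^{\star T}$
and $f_1$ has no pole along $z_i=z_j$ for $i,j\le l$. The composition is
\begin{equation}\label{eq:circ}
\begin{split}
(Y\circ_1X)_\la(a\otimes f_0f_1)
=Y_{\la_1+\dots+\la_l,\la_{l+1},\dots,\la_m}\bigl(
&X_{\la_1-\dd_{z_1},\dots,\la_l-\dd_{z_l}}(a_1\otimes\dots\otimes a_l\otimes f_0)\\
&\otimes a_{l+1}\otimes\dots\otimes a_m\otimes f_1|_{z_1=\dots=z_l=z_*}\bigr).
\end{split}
\end{equation}
The derivatives act on $f_1$ before it is restricted, and $z_*$ is the first
variable of $Y$. If $l=0$, then $f_1$ is viewed as independent of $z_*$.

The space $\h^m$ consists of the operations that change sign when two of the
triples $(a_j,\la_j,z_j)$ are exchanged. Let $Y\bx X$ be the alternating sum of
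$Y\circ_1X$ over the $(l,m-l)$-shuffles. The bracket of $\h$ is
$[Y,X]=Y\bx X-(-1)^{(m-l)(l-1)}X\bx Y$. By \cite[Thm.\ 6.12]{BDSHK19}, the
elements $X\in\h^2$ with $X\bx X=0$ are the non-unital vertex algebra structures
on $(V,\dd)$, via
$$
X_{\la,-\la-\dd}(a\otimes b\otimes z_{21}^{-1})={:}ab{:}+\int_0^\la[a_\mu b]\,d\mu\,,
\qquad X_{\la,-\la-\dd}(a\otimes b\otimes1)=[a_\la b]\,.
$$
We denote by $X_0$ the structure with ${:}ab{:}=ab$ and $[a_\la b]=0$.

\subsection{The cohomology of $X_0$}

A \emph{variational $m$-cochain} is a skewsymmetric sesquilinear map
$V^{\otimes m}\to V_m$ that obeys the Leibniz rule in every argument
\cite{DSK13}. The next result is a consequence of \cite[Thm.\ 5.1]{BDSHK20} and
\cite[Thm.\ 1.1]{BDSHKV21}.

\begin{theorem}[{\cite[Thm.\ 6.8]{BDSK21}}]\label{thm:hkr}
The map $X\mapsto X(\,\cdot\otimes1)$ induces an isomorphism from
$H^m(\h,\ad X_0)$ onto the space of variational $m$-cochains.
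\end{theorem}

\section{Polyvector fields and graphs}\label{sec:3}

\subsection{Variational polyvector fields}

Adjoin to $V$ odd variables $\theta_i^{(k)}=\dd^k\theta_i$, and call the resulting
differential superalgebra $\mc A$. The space of \emph{variational polyvector
fields} is $\g=\mc A/\dd\mc A=\bigoplus_m\g^m$, where $m$ is the degree in
$\theta$. We write $|P|=m$ for $P\in\g^m$. For $\phi=u_i$ or $\theta_i$, set
$$
D_\phi(x)=\sum_{k\ge0}x^k\frac{\dd}{\dd\phi^{(k)}}\,,\qquad\text{so that}\quad
D_\phi(x)\circ\dd=(\dd+x)\circ D_\phi(x)\,.
$$
One identifies $P\in\g^m$ with the variational $m$-cochain determined by
\begin{equation}\label{eq:ident}
u_{i_1}\otimes\dots\otimes u_{i_m}\mapsto
D_{\theta_{i_1}}(\la_1)\cdots D_{\theta_{i_m}}(\la_m)P\,.
\end{equation}
This is a bijection. The variational Schouten bracket, in its graded symmetric
form, is
\begin{equation}\label{eq:schouten}
\ell_2(P,P')=\sum_i\Bigl(\frac{\delta P}{\delta\theta_i}\frac{\delta P'}{\delta u_i}
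+(-1)^{|P|}\frac{\delta P}{\delta u_i}\frac{\delta P'}{\delta\theta_i}\Bigr).
\end{equation}
The elements $\pi\in\g^2$ with $\ell_2(\pi,\pi)=0$ are the Poisson vertex algebra
structures on $V$ \cite{DSK13}.

\subsection{Weights}

An \emph{$(n,m)$-graph} $\Ga$ has $n$ interior vertices $1,\dots,n$, $m$ boundary
vertices $\bar1,\dots,\bar m$, and an ordered list of directed edges, each
starting at an interior vertex. Multiple edges are allowed. Tadpoles are excluded
until Section \ref{sec:6}. For $v=\bar\jmath$ we write $z_v=z_j$ and
$\la_v=\la_j$. For interior $v$ we put $\la_v=0$ and $\dd_{z_v}=0$.

Attach a variable $x_e$ to each edge and a variable $y_v$ to each vertex. Set
$$
\dv_vx=\sum_{e\text{ from }v}x_e-\sum_{e\text{ to }v}x_e\,,\qquad
M_\Ga=\Bigl\{(y_v)\ \text{real}\ \Big|\ \sum_vy_v=0\Bigr\}\,.
$$
Let $\mc O(M_\Ga)$ be the algebra of complex polynomials on $M_\Ga$. The tensor
factors of $\mc A^{\otimes n}\otimes V^{\otimes m}$ are indexed by the vertices.
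To $e=(v\to w)$ we attach the odd operator
$\Delta_e=\sum_iD^{v}_{\theta_i}(-x_e)D^{w}_{u_i}(x_e)$, where a superscript
indicates the factor acted upon. Let $\Delta_\Ga$ be the ordered product of the
$\Delta_e$. Then
\begin{equation}\label{eq:comm}
\Delta_\Ga\circ\dd_v=(\dd_v-\dv_vx)\circ\Delta_\Ga\,.
\end{equation}

\begin{definition}
A \emph{weight} on $\Ga$ is a linear map
$W\colon\mb C[x_e]\otimes\mc O_m^{\star T}\to\mc O(M_\Ga)$ such that
\begin{align}
W((\dv_vx)p\otimes f)+W(p\otimes\dd_{z_v}f)&=y_v\,W(p\otimes f)\,,\label{eq:W1}\\
W(p\otimes z_{ij}f)&=(\dd_{y_{\bar\jmath}}-\dd_{y_{\bar\imath}})W(p\otimes f)\,.
\label{eq:W2}
\end{align}
\end{definition}

Given a weight and $P=P_1\otimes\dots\otimes P_n$, define
\begin{equation}\label{eq:B}
B_{\Ga,W}(P)_\la(a\otimes f)=
\mathrm{mult}\Bigl(W\bigl(\Delta_\Ga(P\otimes a)\otimes f\bigr)
\big|_{y_v=\la_v+\dd_v}\Bigr)\Big|_{\theta=0}\in V_m\,,
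\end{equation}
where $\mathrm{mult}$ multiplies the tensor factors. By \eqref{eq:comm} and
\eqref{eq:W1}, this vanishes if some $P_v$ lies in $\dd\mc A$, and it satisfies
the first condition in \eqref{eq:sesq}. The second follows from \eqref{eq:W2}.
So $B_{\Ga,W}$ maps $\g^{\otimes n}$ to chiral operations. When $m=0$, the same
formula without the substitution $\theta=0$ defines a map
$L_{\Ga,W}\colon\g^{\otimes n}\to\g$.

\subsection{Composition of weights}

Let $\Ga'$ and $\gamma$ be graphs with weights $W'$ and $W''$. We insert $\gamma$
at a vertex $*$ of $\Ga'$, in one of two situations:
\begin{enumerate}[(I)]
\item $*$ is the first interior vertex, and $\gamma$ has $l=0$ boundary vertices;
\item $*$ is the first boundary vertex, and $\gamma$ has $l\ge0$ boundary vertices.
\end{enumerate}
Let $\Ga$ be obtained by replacing $*$ with $\gamma$ and reattaching the ends of
edges at $*$ to vertices of $\gamma$, so that $\Ga'=\Ga/\gamma$. The vertices of
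$\gamma$ are listed first, and its edges last. Write $x=(x',x'')$, where $x''$
belongs to $\gamma$. For $p=p'(x')p''(x'')$ and $f=f_0f_1$ as in \eqref{eq:circ},
put $q=W''(p''\otimes f_0)$ and
\begin{equation}\label{eq:Wcirc}
(W'\circ W'')(p\otimes f)=
W'\Bigl(p'\,q\bigl((y_w-\dv_wx'-\dd_{z_w})_{w\in\gamma}\bigr)\otimes
f_1\big|_{z_1=\dots=z_l=z_*}\Bigr)\,.
\end{equation}
Here the $y_w$ are treated as constants when $W'$ is applied, the derivatives act
on $f_1$ before it is restricted, and $y_*=\sum_{w\in\gamma}y_w$. By
\eqref{eq:W1} for the vertex $*$, the choice of a polynomial representing $q$ is
immaterial.

\begin{lemma}\label{lem:comp}
In case {\rm(I)}, substituting $L_{\gamma,W''}$ into the first argument of
$B_{\Ga',W'}$ gives $\sum_\Ga B_{\Ga,W'\circ W''}$, and likewise with $L$ in place
of $B$. In case {\rm(II)},
$$
B_{\Ga',W'}(P')\circ_1B_{\gamma,W''}(P'')=\sum_\Ga B_{\Ga,W'\circ W''}(P''\otimes P')\,.
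$$
The sums run over all ways of reattaching the edges.
\end{lemma}

\begin{proof}
By \eqref{eq:circ} and \eqref{eq:B}, the element placed at $*$ is the product of
the tensor factors of
$q\bigl((\la_w+\dd_w-\dd_{z_w})_w\bigr)\Delta_\gamma(\cdots)$. Apply
$\Delta_{\Ga'}$ to it. The Leibniz rule distributes each end of an edge at $*$
over the vertices of $\gamma$, which produces the sum over $\Ga$. By
\eqref{eq:comm}, moving $\Delta_{\Ga'}$ past $q$ replaces $\dd_w$ by
$\dd_w-\dv_wx'$. Finally, $\la_*+\dd_*$ acts on the product as
$\sum_w(\la_w+\dd_w)$. This is \eqref{eq:Wcirc}. In case (II) no edge starts at
$*$ and the inserted element is even, so no sign arises.
\end{proof}

\section{$\Gamma$-densities and $\Gamma$-weights}\label{sec:4}

\subsection{Configuration spaces}

Write points of the plane as $\zeta=t+is$. For $n\ge2$, let $C_n$ be the space of
$n$ distinct labeled points in the plane, modulo translations and positive
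dilations. For $2n+m\ge2$, let $C_{n,m}$ be the space of $n$ points with $s>0$
and $m$ points with $s=0$, all distinct and labeled, modulo real translations and
positive dilations. Their dimensions are $2n-3$ and $2n+m-2$. The boundary points
may come in any order, and the components $C^\sigma_{n,m}$ are indexed by these
orderings $\sigma$. Below, $C$ stands for either space. For $C_n$ we put $m=0$.

Configurations are oriented by
$\bigwedge_{v=1}^n(dt_v\wedge ds_v)\wedge dt_{\bar1}\wedge\dots\wedge dt_{\bar m}$.
We orient $C$ so that the translations, the dilation and $C$, in this order, give
that orientation.

We use the compactifications of \cite[Sec.\ 5]{Kon03}. They are compact manifolds
with corners. The directions of $\zeta_w-\zeta_v$, and for $C_{n,m}$ also those
of $\bar\zeta_w-\zeta_v$, extend smoothly to them. The faces of codimension one
correspond to \emph{clusters} $S$ of two kinds:
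\begin{enumerate}[(I)]
\item $n''\ge2$ interior points collide away from the real line (or anywhere, in
the case of $C_n$);
\item $n''$ interior and $l$ boundary points, $2n''+l\ge2$, collide on the real line.
\end{enumerate}
With the collision point $*$ listed first, the oriented faces are
\begin{equation}\label{eq:faces}
\begin{aligned}
&C_{n'}\times C_{n''}&&\text{for }C_n\,,\\
&(-1)^{m+1}\,C_{n',m}\times C_{n''}&&\text{for }C_{n,m}\text{, type (I)}\,,\\
&(-1)^{l(m-l)}\,C_{n',m-l+1}\times C_{n'',l}&&\text{for }C_{n,m}\text{, type (II)}\,.
\end{aligned}
\end{equation}
In the last line the cluster contains $\bar1,\dots,\bar l$; for other subsets one
also multiplies by the sign of the shuffle. We denote the total sign by
$\epsilon_S$.

To verify the signs, write a neighborhood of the face as
$C'\times\mb R_{>0}\times C''$, where the middle coordinate is the size of the
cluster. The outward normal decreases the size, which gives $(-1)^{\dim C'+1}$.
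In type (II), one must first move $\mb R_{>0}\times C''$ past the other $m-l$
boundary coordinates, which gives a further $(-1)^{(l+1)(m-l)}$.

\subsection{$\Gamma$-densities}

For $\psi\in C_c^\infty(\mb R)$, consider the smooth form on the circle
$$
\varpi_\psi=\psi\Bigl(\frac{\cos\alpha}{|\sin\alpha|}\Bigr)\frac{d\alpha}{2\sin^2\alpha}\,.
$$
It is odd under $\alpha\mapsto-\alpha$, and its integral is $\int\psi$. For an
edge $e=(v\to w)$, let $\omega_\psi(e)$ be the pullback of $\varpi_\psi$ by
$\arg(\zeta_w-\zeta_v)$. On $C_{n,m}$ we add the pullback by
$\arg(\bar\zeta_w-\zeta_v)$. In terms of the \emph{slopes}
$$
x_e^\pm=\frac{t_w-t_v}{|s_v\pm s_w|}\,,
$$
this reads
\begin{equation}\label{eq:omega}
\omega_\psi(e)=\tfrac12\sgn(s_v-s_w)\,\psi(x_e^-)\,dx_e^-+\tfrac12\,\psi(x_e^+)\,dx_e^+\,,
\end{equation}
where the second term is omitted on $C_n$. The form $\omega_\psi(e)$ is closed
and smooth on the compactification. On $C_{n,m}$ it vanishes on any face where
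$\zeta_v$ becomes real while staying away from $\zeta_w$.

\begin{definition}
Let $\Ga$ be an $(n,m)$-graph with $N=\dim C$ edges. The
\emph{$\Ga$-density} $\rho_{\Ga,\sigma}$ is the function on $\mb R^N$ defined
almost everywhere by
\begin{equation}\label{eq:rho}
\int_{C^\sigma}\bigwedge_e\omega_{\psi_e}(e)=
\int_{\mb R^N}\rho_{\Ga,\sigma}(x)\prod_e\psi_e(x_e)\,dx\,.
\end{equation}
If $N\ne\dim C$, we set $\rho_{\Ga,\sigma}=0$. For $C=C_n$ we write
$\rho^\circ_\Ga$.
\end{definition}

Explicitly, $2^N\rho_{\Ga,\sigma}(x)$ is a signed count of the configurations with
slopes $x$, summed over the choice of a term of \eqref{eq:omega} for each edge.
The slopes are semialgebraic functions, so this count is bounded.

\begin{remark}
For the Cauchy density $\psi(x)=1/(\pi(1+x^2))$ one gets
$\varpi_\psi=d\alpha/2\pi$, and \eqref{eq:rho} becomes Kontsevich's integral.
\end{remark}

Let now $\Ga$ have $\dim C-1$ edges. For a cluster $S$, let $\gamma$ be the
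subgraph formed by $S$ and all edges between its vertices. Let $\epsilon_\gamma$
be the sign of the shuffle moving the edges of $\gamma$ to the end of the list.
Call $S$ \emph{admissible} if it has type (I), or if it has type (II) and every
edge starting in $S$ ends in $S$.

\begin{lemma}\label{lem:stokes}
For every $\sigma$, we have almost everywhere
\begin{equation}\label{eq:stokes}
\sum_{S,\sigma',\sigma''}\epsilon_S\,\epsilon_\gamma\;
\rho_{\Ga/\gamma,\sigma'}(x')\,\rho_{\gamma,\sigma''}(x'')=0\,.
\end{equation}
The sum runs over admissible clusters and over the orderings $\sigma',\sigma''$
that induce $\sigma$. Each density is taken on the corresponding factor of
\eqref{eq:faces}.
\end{lemma}

\begin{proof}
Apply Stokes' formula to the closed form $\bigwedge_e\omega_{\psi_e}(e)$ on the
compactification of $C^\sigma$. It vanishes on the faces of inadmissible clusters.
On the other faces, the form of an edge outside $\gamma$ restricts to the
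corresponding form on the first factor. The form of an edge of $\gamma$ restricts
to the corresponding form on the second factor; in type (I) this uses that the
direction of $\bar\zeta_w-\zeta_v$ is constant on the face. Hence the left side of
\eqref{eq:stokes} integrates to zero against every product $\prod_e\psi_e(x_e)$.
\end{proof}

\subsection{Laplace transforms}

For an ordering $\sigma$, let $K_\sigma\subset\mb R^m$ be the cone spanned by the
differences $\mathbf e_i-\mathbf e_j$ of basis vectors, with $i$ preceding $j$. It
lies in the hyperplane $\sum_j\eta_j=0$ and contains no line. For
$f\in\mc O_m^{\star T}$, there is a unique tempered distribution $\hat f_\sigma$
on this hyperplane, supported in $K_\sigma$, such that
$$
f(z)=\langle\hat f_\sigma(\eta),e^{\eta\cdot z}\rangle
\quad\text{for all real $z$ ordered according to $\sigma$.}
$$
Indeed, polynomials correspond to distributions supported at $0$, products
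correspond to convolutions, and for real $z_{ij}\ne0$ and $k\geq0$,
\begin{equation}\label{eq:laplace}
z_{ij}^{-k-1}=-\int_{\tau=0}^{\infty}\frac{(-\xi)^k}{k!}\,e^{\xi z_{ij}}\,d\xi\,,
\qquad\xi=\tau z_{ji}\,.
\end{equation}
This transform plays the role that the $\Ga$-Fourier transform and the
convolution product play in \cite{BDSHK20}. It turns $\dd_{z_j}$ into $\eta_j$,
and $z_{ij}$ into $\dd_{\eta_j}-\dd_{\eta_i}$. We regard $\eta$ as an element of
$M_\Ga$ supported on the boundary vertices.

\begin{lemma}\label{lem:proper}
Let $x$ be a vector of slopes of a configuration in $C^\sigma$, for any choice of
signs $\pm$, or a limit of such vectors. Let $\eta\in K_\sigma$ and
$y=\dv x+\eta$. Then $|x_e|\le\|y\|$ and $|\eta_j|\le m\|y\|$, where
$\|y\|=\sum_v|y_v|$.
\end{lemma}

\begin{proof}
The inequalities pass to limits, so let $x$ come from a configuration. Write
$\eta=\sum\xi_{ij}(\mathbf e_i-\mathbf e_j)$, summed over $i$ preceding $j$, with
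$\xi_{ij}\ge0$. View the $x_e$ and $\xi_{ij}$ as currents. All of them flow from
left to right. So, for a vertical line that avoids the vertices, the sum of the
$y_v$ to its left equals the sum of the absolute values of the currents crossing
it. Every nonzero current crosses such a line.
\end{proof}

\subsection{$\Gamma$-weights}

We give $M_\Ga$ the measure $dy$, the product of the $dy_v$ over all vertices but
one. It identifies polynomials with distributions.

\begin{definition}
The \emph{$\Ga$-weight} of $p\otimes f$ is the distribution on $M_\Ga$ given by
\begin{equation}\label{eq:weight}
\langle W_\Ga(p\otimes f),\chi\rangle=\sum_\sigma\int
p(x)\,\rho_{\Ga,\sigma}(x)\,
\bigl\langle\hat f_\sigma(\eta),\chi(\dv x+\eta)\bigr\rangle\,dx\,,
\end{equation}
for $\chi\in C_c^\infty(M_\Ga)$. For $C=C_n$ we write $W^\circ_\Ga$.
\end{definition}

By Lemma \ref{lem:proper}, only a compact set of pairs $(x,\eta)$ contributes to
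\eqref{eq:weight}.

\begin{proposition}\label{prop:poly}
The distribution $W_\Ga(p\otimes f)$ is a polynomial, and $W_\Ga$ is a weight.
The same holds for $W_\Ga^\circ$.
\end{proposition}

\begin{proof}
Equations \eqref{eq:W1} and \eqref{eq:W2} hold as identities of distributions, by
the properties of $\hat f_\sigma$. In view of \eqref{eq:W2}, it suffices to prove
polynomiality for $f=\prod_{i<j}z_{ij}^{-k-1}$ with $k\ge0$.

If $n=0$, the only nonzero case is $m=2$. The space $C_{0,2}$ consists of two
points, of which the one with $t_{\bar1}<t_{\bar2}$ is positive and the other
negative. Then \eqref{eq:laplace} gives
\begin{equation}\label{eq:n0}
W_\Ga(1\otimes z_{12}^{-k-1})=-(-y_{\bar1})^k/k!\,.
\end{equation}

Let $n\ge1$. Form $\widetilde\Ga$ by adding to $\Ga$ an edge
$\bar\imath\to\bar\jmath$ for every $i<j$. If $\widetilde\Ga$ is disconnected, it
has a component with only interior vertices. Translating that component
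horizontally changes no slope, so $\rho_{\Ga,\sigma}=0$. Assume therefore that
$\widetilde\Ga$ is connected, and give the new edges the currents
$\xi_{ij}=\tau_{ij}(t_{\bar\jmath}-t_{\bar\imath})$ with $\tau_{ij}>0$. By
\eqref{eq:omega} and \eqref{eq:laplace}, $W_\Ga(p\otimes f)$ is a finite linear
combination of direct images, under the map $y=\dv(x,\xi)$, of top degree forms
\begin{equation}\label{eq:form}
\varepsilon(s)\,\tilde p(x,\xi)\bigwedge_edx_e\wedge\bigwedge_{i<j}d\xi_{ij}
\quad\text{on}\quad C\times\mb R_{>0}^{\binom m2}\,.
\end{equation}
Here each $x_e$ is one of $x_e^\pm$, the sign $\varepsilon(s)$ depends only on the
heights, and $\tilde p$ is a polynomial.

Normalize the heights by $s_1=1$ on $C_{n,m}$, and by $s_1=0$, $|s_2|=1$ on $C_n$.
Outside a null set, the coordinates are then $s$, $\tau$, and $t$ modulo
translation. For fixed $(s,\tau)$, the map $t\mapsto y$ is minus the Laplacian of
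$\widetilde\Ga$ with the positive conductances $1/|s_v\pm s_w|$ and $\tau_{ij}$.
Since $\widetilde\Ga$ is connected, it is a linear isomorphism onto $M_\Ga$. So we
may use $(s,\tau,y)$ as coordinates, with an orientation that does not depend on
$y$. In these coordinates all currents are linear in $y$. Hence \eqref{eq:form}
becomes $R(s,\tau;y)\,ds\,d\tau\,dy$, where $R$ is a polynomial in $y$ of bounded
degree.

The form is absolutely integrable over $\{\|y\|\le1\}$. Indeed, the currents are
bounded there, by the proof of Lemma \ref{lem:proper}, and the semialgebraic map
$(x,\xi)$ has a bounded number of regular preimages over each point. On
polynomials of bounded degree, the $L^1$-norm over $\{\|y\|\le1\}$ dominates a
constant multiple of each coefficient. Thus every coefficient of $R$ is integrable
in $(s,\tau)$, and the direct image $\int R\,ds\,d\tau$ is a polynomial.
\end{proof}

\begin{proposition}\label{prop:quad}
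If $\Ga$ has $\dim C-1$ edges, then
\begin{equation}\label{eq:quad}
\sum_{S\text{ \rm admissible}}\epsilon_S\,\epsilon_\gamma\;W_{\Ga/\gamma}\circ W_\gamma=0\,,
\end{equation}
where $W^\circ$ is used for the factors of the form $C_k$ in \eqref{eq:faces}.
\end{proposition}

\begin{proof}
Substitute the left side of \eqref{eq:stokes} for $\rho_{\Ga,\sigma}$ in
\eqref{eq:weight}. The slopes on a face are limits of slopes in $C^\sigma$, so
Lemma \ref{lem:proper} applies to each term separately. In particular, we may
integrate in stages. It suffices to show that the terms with a given cluster $S$,
summed over $\sigma'$ and $\sigma''$, give
$(W_{\Ga/\gamma}\circ W_\gamma)(p\otimes f)$.

Let $p=p'p''$ and $f=f_0f_1$ be as in \eqref{eq:Wcirc}. Then
$\hat f_\sigma=(\hat f_0)_{\sigma''}*(\hat f_1)_\sigma$. Since $f_1$ has no pole
inside the cluster, $(\hat f_1)_\sigma$ depends only on $\sigma'$. Denote the
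variables of the two factors by $\eta''$ and $\eta'$. Put
$y''=\dv x''+\eta''\in M_\gamma$ and $\kappa=\dv x'+\eta'$, so that $y=y''+\kappa$.

First push forward along $(x'',\eta'')\mapsto y''$ and sum over $\sigma''$. By
definition this yields the polynomial $q=W_\gamma(p''\otimes f_0)$. Next use the
exact sequence
$$
0\to M_\gamma\to M_\Ga\to M_{\Ga/\gamma}\to0\,,
$$
which is compatible with the measures, and denote its projection by a bar. We have
$$
\int_{M_\gamma}q(y'')\,\chi(y''+\kappa)\,dy''
=\int_{\bar y=\bar\kappa}q\bigl((y_w-\dv_wx'-\eta'_w)_{w\in\gamma}\bigr)\,\chi(y)\,.
$$
Expand $q$ on the right into monomials in $y_w$, $x'$ and $\eta'_w$.
Multiplication of $(\hat f_1)_\sigma$ by $\eta'_w$ amounts to applying $\dd_{z_w}$
to $f_1$. After that, $\eta'$ enters only through $\bar\eta'$. The projection
$\eta'\mapsto\bar\eta'$ is proper on the cone spanned by those generators of
$K_\sigma$ that do not lie inside the cluster, and this cone supports
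$(\hat f_1)_\sigma$. The direct image under it is the transform, for $\sigma'$, of
the restriction to $z_1=\dots=z_l=z_*$. The remaining integral over $x'$ and
$\bar\eta'$, summed over $\sigma'$, is therefore $W_{\Ga/\gamma}$ applied as in
\eqref{eq:Wcirc}.
\end{proof}

\section{Relation between polyvector fields and chiral cochains}\label{sec:5}

\subsection{The quasi-isomorphism}

For $n\ge2$ and $n\ge0$ respectively, define
\begin{equation}\label{eq:lU}
\ell_n=\frac1{(2n-3)!}\sum_\Ga L_{\Ga,W^\circ_\Ga}\,,\qquad
U_n=\sum_m\frac1{(2n+m-2)!}\sum_\Ga B_{\Ga,W_\Ga}\,.
\end{equation}
In the first formula $\Ga$ runs over the $(n,0)$-graphs with $2n-3$ edges. In the
second it runs over the $(n,m)$-graphs with $2n+m-2$ edges. On homogeneous
arguments only $m=\sum_v|P_v|-2n+2$ contributes.

Relabeling interior points preserves the orientations, while exchanging two
boundary points reverses them. Hence both maps are graded symmetric, and $U_n$
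takes values in $\h$. If $\g^m$ and $\h^m$ are placed in degree $m-2$, then
$\ell_n$ has degree $1$ and $U_n$ has degree $0$. In this symmetric convention,
the differential of $\h$ is $-\ad X_0$ and its bracket is $(-1)^{m-1}[X,Y]$ for
$X\in\h^m$.

For $I\subset\{1,\dots,n\}$, let $P_I$ be the corresponding list of arguments and
$|P_I|$ its total degree in $\theta$. Let $\epsilon(I)$ be the Koszul sign of the
reordering $(P_I,P_{I^c})$. We drop the subscripts of $\ell$ and $U$ when the
arguments determine them.

\begin{theorem}\label{thm:main}
Let $V$ be an algebra of differential polynomials in finitely many variables.
\begin{enumerate}[(a)]
\item The maps $\ell_n$ define an $L_\infty$-structure on $\g$:
\begin{equation}\label{eq:Linf}
\sum_{2\le|I|<n}\epsilon(I)\,\ell\bigl(\ell(P_I),P_{I^c}\bigr)=0\,.
\end{equation}
Moreover, $\ell_2$ is the Schouten bracket \eqref{eq:schouten}, and $\ell_n=0$ for
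odd $n$.
\item We have $U_0=X_0$, and $(U_n)_{n\ge1}$ is an $L_\infty$-morphism from $\g$
to $\h$:
\begin{equation}\label{eq:morph}
\sum_{|I|\ge2}\epsilon(I)\,U\bigl(\ell(P_I),P_{I^c}\bigr)
=\sum_I\epsilon(I)\,(-1)^{|P_I|-1}\,U(P_I)\bx U(P_{I^c})\,.
\end{equation}
\item The map $U_1\colon(\g,0)\to(\h,\ad X_0)$ is a quasi-isomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
First, by Lemma \ref{lem:comp}, the left side of \eqref{eq:Linf} is a sum over
graphs $\Ga$ with $2n-4$ edges. Reordering the odd operators $\Delta_e$ produces
the sign $\epsilon_\gamma$. So the weight of $\Ga$ is $1/(2n-4)!$ times the left
side of \eqref{eq:quad} for $C_n$, and it vanishes.

For a single edge, $\rho^\circ_\Ga=1$ and $W^\circ_\Ga$ substitutes $\pm y_1$ for
$x_e$. The two directions of the edge give the two terms of \eqref{eq:schouten}.
The reflection $s\mapsto-s$ changes the sign of each of the $2n-3$ forms
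$\omega_\psi(e)$, and it multiplies the orientation of $C_n$ by $(-1)^{n-1}$.
Hence $\rho^\circ_\Ga=(-1)^n\rho^\circ_\Ga$. This proves (a).

Next, \eqref{eq:n0} and \eqref{eq:W2} give
$U_0(a\otimes b\otimes z_{21}^{-1})=ab$ and $U_0(a\otimes b\otimes1)=0$. So
$U_0=X_0$. Apply Lemma \ref{lem:comp} and Proposition \ref{prop:quad} to $C_{n,m}$
in the same way as above. With the signs \eqref{eq:faces}, we obtain in $\h^m$
$$
(-1)^{m+1}\sum_I\epsilon(I)\,U(\ell(P_I),P_{I^c})
+\sum_I\epsilon(I)\,(-1)^{l(m-l)}\,U(P_{I^c})\bx U(P_I)=0\,,
$$
where $l$ is the arity of $U(P_I)$. Modulo $2$, we have $|P_I|\equiv l$ and
$|P_{I^c}|\equiv m-l+1$. Therefore
$$
(-1)^{m}\epsilon(I)(-1)^{l(m-l)}=\epsilon(I^c)(-1)^{m-l}
=\epsilon(I^c)(-1)^{|P_{I^c}|-1}\,.
$$
Exchanging $I$ and $I^c$ in the second sum gives \eqref{eq:morph}. On its right
side, the terms with $I$ or $I^c$ empty add up to $-[X_0,U_n(P)]$, and the others
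pair up into brackets. This proves (b).

Finally, \eqref{eq:morph} for $n=1$ says that $U_1(P)$ is a cocycle. On $C_{1,m}$,
put the interior point at $i$. An edge to $\bar\jmath$ then has slope
$t_{\bar\jmath}$. So the density vanishes unless each boundary vertex receives
exactly one edge, and $\sum_\sigma\rho_{\Ga,\sigma}=1$ when the edges are listed
in the order of their targets. For $f=1$, the weight $W_\Ga$ substitutes
$-y_{\bar\jmath}$ for the variable of the $j$-th edge. Thus
$U_1(P)(\,\cdot\otimes1)$ is the variational cochain \eqref{eq:ident}, and (c)
follows from Theorem \ref{thm:hkr}.
\end{proof}

\subsection{Deformations and their cohomology}

We use the following form of the Goldman--Millson theorem \cite{DR15}. Let a
filtered $L_\infty$-morphism of complete filtered $L_\infty$-algebras have a
linear term that is a quasi-isomorphism on every step of the filtration. Then it
induces a bijection on gauge classes of Maurer--Cartan elements.

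A \emph{formal deformation} of $V$ is an element $X\in X_0+\hbar\h^2[[\hbar]]$
with $X\bx X=0$. Two of them are equivalent if they are related by an automorphism
of $V[[\hbar]]$ that commutes with $\dd$ and $\hbar$ and is the identity modulo
$\hbar$.

\begin{corollary}\label{cor:formal}
Let $\pi\in\hbar\g^2[[\hbar]]$.
\begin{enumerate}[(a)]
\item The element $X(\pi)$ in \eqref{eq:X} is a formal deformation if and only if
$Q(\pi)=0$. In that case $1$ is its vacuum vector. The map $\pi\mapsto X(\pi)$ is
a bijection from gauge classes of solutions of \eqref{eq:master} to equivalence
classes of formal deformations.
\item If $Q(\pi)=0$, then $H(\h[[\hbar]],\ad X(\pi))\simeq H(\g[[\hbar]],d_\pi)$.
\item A Poisson vertex algebra structure $\pi_1$ on $V$ is the first order term of
the $\la$-bracket of a formal deformation if and only if \eqref{eq:master} has a
solution $\pi=\hbar\pi_1+O(\hbar^2)$. Every $\pi_1$ can be quantized modulo
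$\hbar^4$.
\end{enumerate}
\end{corollary}

\begin{proof}
Equation \eqref{eq:morph} gives
\begin{equation}\label{eq:XX}
-X(\pi)\bx X(\pi)=\sum_{n\ge0}\frac1{n!}\,U_{n+1}(Q(\pi),\pi,\dots,\pi)\,.
\end{equation}
Since $U_1$ is injective, this proves the first claim. Let $n\ge1$, and suppose a
boundary vertex of an $(n,2)$-graph receives no edge. Then the form in
\eqref{eq:rho} is pulled back from $C_{n,1}$, so it vanishes. Hence
$U_n(\pi,\dots,\pi)$ kills $1\otimes b\otimes f$, and $1$ is the vacuum. The
bijection is the Goldman--Millson theorem.

For (b), the map $P\mapsto\sum_nU_{n+1}(P,\pi,\dots,\pi)/n!$ intertwines $d_\pi$
and $-\ad X(\pi)$, by \eqref{eq:morph}. Modulo $\hbar$ it is $U_1$, so it is a
quasi-isomorphism. For (c), the first order term of the $\la$-bracket is invariant
under equivalence, and for $X(\pi)$ it is $\pi_1$. The last claim follows from
\eqref{eq:XX}, because $Q(\hbar\pi_1)=O(\hbar^4)$.
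\end{proof}

Now give each $u_i$ a positive integer degree $d_i$, give $\theta_i$ the degree
$-d_i$, and give $\dd$ the degree $0$. Let $\mc V$ be a vertex algebra with an
exhaustive increasing $\mb Z_+$-filtration by $\mb C[\dd]$-submodules such that
$$
{:}\mathrm F^p\,\mathrm F^q{:}\subset\mathrm F^{p+q}\,,\qquad
[{\mathrm F^p}_\la\mathrm F^q]\subset\mathrm F^{p+q-1}[\la]\,,\qquad
\gr\mc V\simeq V\,,
$$
the last being an isomorphism of graded differential algebras. The universal
affine, Virasoro and $W$-algebras attached to Lie algebras have such filtrations
(see \cite{BDSK21}). The \emph{bounded cohomology} of \cite{BDSK21} is defined by
the cochains that raise the filtration by a bounded amount.

\begin{corollary}\label{cor:free}
Every such $\mc V$ is isomorphic to $(V,X(\pi))$, where $\pi\in\g^2$ solves
\eqref{eq:master} and has only components of negative degree. The sum
\eqref{eq:master} is finite, and so are \eqref{eq:X} and \eqref{eq:dpi} on any
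given arguments. The bounded cohomology of $\mc V$ is $H(\g,d_\pi)$.
\end{corollary}

\begin{proof}
The components of $V$ of positive degree are free over $\mb C[\dd]$. So we may
identify $\mc V$ with $V$ as a filtered $\mb C[\dd]$-module. Its vertex algebra
structure is then $X_0+\sum_{k\ge1}X_k$, where $X_k$ has degree $-k$. The maps
$\ell_n$ and $U_n$ preserve the degree. The cochains of a given degree form a
direct summand of $(\h,\ad X_0)$, so $U_1$ is a quasi-isomorphism in each degree.
Apply the Goldman--Millson theorem to the products of the components of negative
degree of $\g$ and of $\h$. The degree is bounded below on $V$ and on each $\g^m$,
which gives the finiteness claims. The chain map in the proof of Corollary
\ref{cor:formal}(b) lands in the bounded cochains. Their filtration by degree is
exhaustive and complete, and the associated graded map is $U_1$. Hence the chain
map is a quasi-isomorphism.
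\end{proof}

\subsection{Examples}

\begin{example}\label{ex:l4}
We compute $\ell_4$. If $k\geq2$ vertices of $\Ga$ span more than $2k-3$ edges,
then $\rho^\circ_\Ga=0$, because the forms of these edges come from $C_k$. So only
Laman graphs occur in $\ell_n$. Reversing an edge only replaces $x_e$ by $-x_e$ in
$\rho^\circ_\Ga$. For $n=4$ it therefore suffices to treat the graph with edges
$$
3\to4\,,\quad3\to1\,,\quad1\to4\,,\quad3\to2\,,\quad2\to4\,,
$$
whose variables we call $c,a_1,b_1,a_2,b_2$.

The regions $s_4>s_3$ and $s_4<s_3$ contribute equally, by reflection. This
cancels the factor $\frac12$ of the first edge, and we may take $\zeta_3=0$ and
$\zeta_4=c+i$. A further point $t+is$, joined to these two, has slopes $a=t/|s|$
and $b=(c-t)/|1-s|$. For given $a,b,c$, its height is a zero of the function
$F(s)=a|s|+b|1-s|-c$, and
$$
da\wedge db=-\frac{F'(s)}{|s|\,|1-s|}\,dt\wedge ds\,.
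$$
The product of the two signs in \eqref{eq:omega} is $+1$ for $0<s<1$ and $-1$
otherwise. Since $F$ has the same sign at $\pm\infty$, the signed count of zeros
is $\sgn F(0)-\sgn F(1)$. Therefore
$$
\rho^\circ_\Ga=\frac1{16}\prod_{j=1,2}\bigl(\sgn(b_j-c)-\sgn(a_j-c)\bigr)\,.
$$
We have $y_j=b_j-a_j$ for $j=1,2$ and $y_3=c+a_1+a_2$. On the support,
$c=a_j+r_jy_j$ with $0\le r_j\le1$. Changing variables, we find
\begin{equation}\label{eq:l4}
W^\circ_\Ga(p)=\frac{y_1y_2}{12}\int_0^1\!\!\int_0^1
p(c,a_1,b_1,a_2,b_2)\,dr_1\,dr_2\,,
\end{equation}
where $c=\frac13(y_3+r_1y_1+r_2y_2)$, $a_j=c-r_jy_j$ and $b_j=a_j+y_j$.
\end{example}

\begin{example}
Let the $u_i$ be a basis of a Lie algebra, with structure constants $c_{ij}^k$,
Killing form $\kappa$, and an invariant symmetric form $(\cdot|\cdot)$. Let $\pi$
be the affine bracket $\{a_\la b\}=[a,b]+\la(a|b)$. As $\pi$ has degree at most
one in $u$, each interior vertex can receive at most one edge. Hence
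$\ell_n(\pi,\dots,\pi)=0$ for $n\ge4$, and $Q(\pi)=0$.

For the same reason, the only correction to the $\la$-bracket of two generators
comes from the graph with edges $1\to2$, $2\to1$, $1\to\bar1$, $2\to\bar2$. Its
two labelings cancel the factor $1/2!$ in \eqref{eq:X}. Let $x,x'$ be the first
two variables, and put $\zeta_1=i$, $\zeta_2=t+is$. Then $x=t/A$ and $x'=-t/A'$
with $A,A'\in\{|1-s|,1+s\}$, and
$$
dx\wedge dx'=\frac{t}{AA'}\,dt\wedge d\log(A'/A)\,.
$$
Each of the two choices with $A\ne A'$ covers one half of the region $xx'<0$
twice, with the sign of $x$. So $\sum_\sigma\rho_{\Ga,\sigma}$ equals
$\frac12\sgn x$ on this region and zero elsewhere. It follows that
$W_\Ga(1\otimes1)=\frac12(y_1+y_{\bar1})$. On the other hand, $\Delta_\Ga$ sends
$\pi\otimes\pi\otimes u_i\otimes u_j$ to
$-\sum_{k,l}c_{ki}^lc_{lj}^k=-\kappa(u_i,u_j)$. Thus
$$
[a_\la b]=[a,b]+\la\bigl((a|b)-\tfrac12\kappa(a,b)\bigr)\,.
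$$
In particular, \eqref{eq:X} sends the classical level zero to the critical level.
\end{example}

\section{Relation to the odd graph complex}\label{sec:6}

\subsection{Universal operations}

In this section all graphs are connected, have only interior vertices, and may
have tadpoles. The \emph{loop order} of a graph with $n$ vertices and $N$ edges is
$g=N-n+1$. A \emph{universal operation} $\Phi$ assigns a weight $\Phi(\Ga)$ to
each such graph, invariantly under relabeling the vertices and skewsymmetrically
in the edges. It acts on $\g$ by $\frac1{N!}\sum_\Ga L_{\Ga,\Phi(\Ga)}$, with
degree $N-2g$.

For $r$ large, this action determines $\Phi$. To see this, evaluate it on
monomials that use a separate generator for each edge and one more generator for
each vertex. By Lemma \ref{lem:comp}, whose proof allows tadpoles, the universal
operations form a graded Lie algebra under insertion. Let $\G$ be its part of
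positive loop order, completed with respect to $g$, with the differential
$\delta=[\ell_2,\cdot\,]$. Its Maurer--Cartan elements are the \emph{universal
deformations} of the Schouten bracket. By Proposition \ref{prop:quad},
$\ell_4+\ell_6+\cdots$ is one of them.

If the edges are numbered $e_1,\dots,e_N$, then
\begin{equation}\label{eq:delta}
(\delta\Phi)(\Ga)=\sum_k(-1)^k\,\Phi(\Ga/e_k)\,.
\end{equation}
Here $\Phi(\Ga/e_k)$ is extended to $\Ga$ by linearity over $\mc O(M_\Ga)$. The
sum omits the tadpoles. It also omits the edges with a univalent end, whose terms
cancel against the insertion of $\Phi$ into $\ell_2$.

Recall Kontsevich's odd graph complex $\GC$ \cite{Kon93}. Its elements assign to
each connected unoriented graph with all valences at least $3$ a vector in the
line $\det(E)^*\otimes\det(H_1)^*$, compatibly with isomorphisms. Here $E$ is the
set of edges and $H_1$ is the first homology of the graph. The differential is
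dual to the contraction of edges other than tadpoles. We take the degree to be
the number of vertices minus one.

\begin{theorem}\label{thm:graph}
In each loop order $g\ge2$ we have $H(\G)\simeq H(\GC)$. In loop order $1$, the
cohomology of $\G$ is one-dimensional in the degrees $2,6,10,\dots$ and zero
otherwise. In particular, $H^k(\G)=0$ for $k\le0$, while $H^1(\G)$ is
one-dimensional and lies in loop order $2$.
\end{theorem}

\begin{proof}
First, we rewrite the weights. The vector group $H=H_1(\Ga,\mb C)$ is the kernel
of $\dv$. It acts on $\mb C[x_e]$ by translations, with invariants
$\mc O(M_\Ga)$. A weight $W$ is a map $\mb C[x_e]\to\mc O(M_\Ga)$ linear over the
invariants, so it defines a linear functional on the polynomials on each coset
$x+H$. Given $h\in\mc O(H)$, apply this functional to
$\tilde x\mapsto h(x-\tilde x)$. The result is a polynomial in $x$. In this way
\begin{equation}\label{eq:hom}
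\{\text{weights on }\Ga\}\simeq\Hom_H(\mc O(H),\mb C[x_e])\,.
\end{equation}
Indeed, after choosing a complement to $H$, both sides become
$\Hom(\mc O(H),\mc O(M_\Ga))$. Contraction of an edge $e$ as in \eqref{eq:delta}
preserves $H$. Under \eqref{eq:hom}, the extension from $\Ga/e$ to $\Ga$ is the
inclusion of the polynomials that do not involve $x_e$.

Collect together all choices of directions on an unoriented graph. This replaces
$\mb C[x_e]$ by $K^{\otimes E}$, where $K=\mb C[x]\oplus\mb C[x]$ and $x$ is
measured along a reference direction. It is an injective rational $H$-module,
being a sum of copies of $\mc O(H)$. Let
$$
I=(K\to K^{\otimes2}\to K^{\otimes3}\to\cdots)\,,
$$
with the differential given by the alternating sum of the insertions of
$1=(1,1)\in K$. The augmented complex $\mb C\to I$ is contracted by any linear
functional on $K$ that sends $1$ to $1$. We also need that
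\begin{equation}\label{eq:ext}
\Ext^j_H(\mc O(H),\mb C)=\det(H)^*\ \text{ for }j=g\,,\quad\text{and }0\text{ otherwise.}
\end{equation}
To see this, resolve $\mb C$ by the polynomial de Rham complex of $H$. Applying
$\Hom_H(\mc O(H),\cdot\,)$ gives the Koszul complex of the ring of formal power
series $\mc O(H)^*$.

Next, fix $g$ and filter $\G$ by the number of non-bivalent vertices. The
filtration is finite in each degree. Unless $\Ga$ is a polygon, erasing its
bivalent vertices gives a graph $\Ga_0$. The associated graded complex splits
according to $\Ga_0$. The summand of $\Ga_0$ is the space of
$\mathrm{Aut}(\Ga_0)$-invariants in
$$
\Hom_H\Bigl(\mc O(H),\bigotimes_{e\in E(\Ga_0)}I_e\Bigr)\,,
$$
where $I_e$ records the subdivisions of $e$. If $e$ has a univalent end, then
$I_e=(\mb C\to I)\otimes K$. This complex is contractible and $H$ acts trivially
on it, so the summand is acyclic.

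Otherwise all valences of $\Ga_0$ are at least $3$, and $I_e=I$ for all $e$. The
tensor product is then an injective resolution of the trivial $H$-module
$\det(E(\Ga_0))^*$. By \eqref{eq:ext}, the cohomology is
$\det(E(\Ga_0))^*\otimes\det(H)^*$, and it lives on graphs with $g$ bivalent
vertices. Its degree is $|E(\Ga_0)|-g$, the number of vertices of $\Ga_0$ minus
one. So the first page is $\GC$ for $g\ge2$.

The differential on that page comes from contracting an undivided edge $e$ of
$\Ga_0$. On the resolutions it inserts $1\in I_e$, which lifts the identity of
$\mb C$. Hence it is the differential of $\GC$. The first page has a single row,
so there are no further differentials.

For $g=1$ only the polygons remain. Their invariants under rotations form the
complex $\Hom_H(\mc O(H),I_{\mathrm{cyc}})$, where $I_{\mathrm{cyc}}$ is Connes'
complex of the cocyclic module $I$. Its terms are injective. The inclusion
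$\mb C\subset K$ is an isomorphism on Hochschild cohomology, hence on cyclic
cohomology, by Connes' exact sequence \cite[Sec.\ 2.2]{Lod92}. Connes' complex for
$\mb C$ has one generator for each $n$-gon with $n$ odd. By \eqref{eq:ext}, this
generator gives a class on $(n+1)$-gons, of degree $n-1$. A reflection acts by
$(-1)^{(n-1)/2}$ on $\det(E)$ and by $-1$ on $H$. So the class survives exactly
when $n\equiv3\pmod4$.

Finally, we compute $H(\GC)$ in low degrees. A graph with a tadpole vanishes,
since flipping the tadpole reverses $\det(H_1)$. This leaves nothing in degree
$0$. In degree $1$ it leaves the graphs with two vertices joined by $k=g+1\ge3$
edges. For $k\ge4$, consider the triangle with sides of multiplicities $1$, $2$
and $k-2$. Only its simple side can be contracted without creating a tadpole. So
a nonzero cochain on the $k$-fold edge is not closed. For $k=3$ we get the theta
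graph. Its automorphisms act trivially on $\det(E)\otimes\det(H_1)$, and it is
closed because graphs of loop order $2$ have at most two vertices.
\end{proof}

\subsection{Uniqueness of the higher brackets}

\begin{lemma}\label{lem:theta}
The class of $\ell_4$ spans $H^1(\G)$.
\end{lemma}

\begin{proof}
Since $\ell_3=0$, the element $\ell_4$ is a cocycle of loop order $2$. We show
that it is not exact. By \eqref{eq:delta}, $\delta$ preserves the number of
univalent vertices, so we may discard the graphs that have any. Then $\Ga_0$ is
the figure eight, the dumbbell or the theta graph. The figure eight gives an
acyclic quotient complex, because it has tadpoles. The other two give direct
summands of the kernel. By Example \ref{ex:l4}, $\ell_4$ lies in the summand of
the theta graph, and it suffices to show that it is not exact there.

Direct the three strands in parallel, so that $H=\{x_1+x_2+x_3=0\}$. Evaluation at
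$1\in\mc O(H)$ maps the summand to the $H$-invariants in $I^{\otimes3}$. In each
factor, average the two components of $K$ and apply
$$
f_0\otimes\dots\otimes f_k\mapsto f_0\,df_1\wedge\dots\wedge df_k\,.
$$
Up to sign, this is a translation equivariant chain map from $I$ to the de Rham
complex of the line. Restricting the product form to $H$, we get a translation
invariant form on $H$. Such forms are closed, so the composite map kills
coboundaries.

By \eqref{eq:l4}, the value of $\ell_4$ at $1$ is
$\frac1{12}(b_1-a_1)(b_2-a_2)$ when the third strand is undivided. A cyclic
permutation of the strands is even, so the resulting form is
$$
\pm\tfrac1{12}\,(dx_1\wedge dx_2+dx_2\wedge dx_3+dx_3\wedge dx_1)\,.
$$
Its restriction to $H$ is $\pm\frac14\,dx_1\wedge dx_2\ne0$.
\end{proof}

\begin{theorem}\label{thm:unique}
Every universal deformation of the variational Schouten bracket is gauge
equivalent to
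$$
\ell^{(c)}=c\,\ell_4+c^2\ell_6+c^3\ell_8+\cdots
$$
for a unique $c\in\mb C$. In particular, the $L_\infty$-structure of Theorem
\ref{thm:main} is not equivalent to the Schouten bracket, and up to scaling it is
the only universal deformation with this property.
\end{theorem}

\begin{proof}
Multiplying loop order $g$ by $c^{g/2}$ is an endomorphism of $\G$, for either
choice of the square root. So $\ell^{(c)}$ is a Maurer--Cartan element. Let
$\alpha=\sum_{g\ge1}\alpha_g$ be any Maurer--Cartan element. The cocycle
$\alpha_1$ is exact by Theorem \ref{thm:graph}, so a gauge transformation removes
it. Then $\alpha_2$ is a cocycle. By Lemma \ref{lem:theta}, we can arrange that
$\alpha_2=c\,\ell_4$. If $\alpha$ and $\ell^{(c)}$ agree below loop order
$g\ge3$, their difference in loop order $g$ is a cocycle. It is exact by Theorem
\ref{thm:graph}, so it can be removed as well. These gauge transformations
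converge, which proves existence.

Suppose $\exp(\sum_g\xi_g)$ takes $\ell^{(c)}$ to $\ell^{(c')}$. In loop order $1$
this says $\delta\xi_1=0$. In loop order $2$ it then says
$(c-c')\ell_4=\delta\xi_2$. Hence $c=c'$, by Lemma \ref{lem:theta}.
\end{proof}

\begin{remark}
The Feynman integrals of \cite{GKW24,WW24}, for one holomorphic and one
topological direction, also give sums over graphs with polynomial weights subject
to quadratic identities. By Theorem \ref{thm:unique}, any such system with binary
term $\ell_2$ is determined up to equivalence by one two-loop number $c$. If
$c\ne0$, its Maurer--Cartan equation is equivalent to \eqref{eq:master} after
rescaling $\pi$. By Corollary \ref{cor:formal}, it then detects quantizability to
all orders.
\end{remark}

\begin{thebibliography}{BDSHKV21}

\bibitem[BDSHK19]{BDSHK19}
B.~Bakalov, A.~De Sole, R.~Heluani, V.~G.~Kac, \emph{An operadic approach to
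vertex algebra and Poisson vertex algebra cohomology}, Jpn. J. Math. 14 (2019);
arXiv:1806.08754.

\bibitem[BDSHK20]{BDSHK20}
B.~Bakalov, A.~De Sole, R.~Heluani, V.~G.~Kac, \emph{Chiral vs classical operad},
Int. Math. Res. Not. (2020).

\bibitem[BDSHKV21]{BDSHKV21}
B.~Bakalov, A.~De Sole, R.~Heluani, V.~G.~Kac, V.~Vignoli, \emph{Classical and
variational Poisson cohomology}, Jpn. J. Math. 16 (2021); arXiv:2101.10939.

\bibitem[BDSK21]{BDSK21}
B.~Bakalov, A.~De Sole, V.~G.~Kac, \emph{Computation of cohomology of vertex
algebras}, Jpn. J. Math. 16 (2021); arXiv:2002.03612.

\bibitem[BH25]{BH25}
P.-H.~Balduf, S.~Hu, \emph{The topological form is the Pfaffian form},
arXiv:2503.09558.

\bibitem[BD04]{BD04}
A.~Beilinson, V.~Drinfeld, \emph{Chiral algebras}, AMS Colloq. Publ. 51, 2004.

\bibitem[BGKWY22]{BGKWY22}
K.~Budzik, D.~Gaiotto, J.~Kulp, J.~Wu, M.~Yu, \emph{Feynman diagrams in
four-dimensional holomorphic theories and the operatope}, arXiv:2207.14321.

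\bibitem[BN26]{BN26}
D.~Butson, S.~Nair, \emph{On the deformation theory of chiral quantizations},
arXiv:2606.27341.

\bibitem[DSK13]{DSK13}
A.~De Sole, V.~G.~Kac, \emph{The variational Poisson cohomology}, Jpn. J. Math. 8
(2013).

\bibitem[DR15]{DR15}
V.~Dolgushev, C.~Rogers, \emph{A version of the Goldman--Millson theorem for
filtered $L_\infty$-algebras}, J. Algebra 430 (2015).

\bibitem[GKW24]{GKW24}
D.~Gaiotto, J.~Kulp, J.~Wu, \emph{Higher operations in perturbation theory},
arXiv:2403.13049.

\bibitem[GWB26]{GWB26}
N.~Garner, B.~R.~Williams, P.-H.~Balduf, \emph{The holomorphic-topological Poisson
sigma model and quantization of affine W-algebras}, arXiv:2611.23377.

\bibitem[Kh26]{Kh26}
A.~Z.~Khan, \emph{Failure of chiral formality}, arXiv:2612.36115.

\bibitem[KZ25]{KZ25}
A.~Z.~Khan, K.~Zeng, \emph{Poisson vertex algebras and three-dimensional gauge
theory}, arXiv:2502.13227.

\bibitem[Kon93]{Kon93}
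M.~Kontsevich, \emph{Formal (non)commutative symplectic geometry}, The Gelfand
Mathematical Seminars 1990--1992, Birkh\"auser, 1993.

\bibitem[Kon03]{Kon03}
M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math.
Phys. 66 (2003).

\bibitem[Lod92]{Lod92}
J.-L.~Loday, \emph{Cyclic homology}, Springer, 1992.

\bibitem[Mer08]{Mer08}
S.~A.~Merkulov, \emph{Exotic automorphisms of the Schouten algebra of polyvector
fields}, arXiv:0809.2385.

\bibitem[Sho08]{Sho08}
B.~Shoikhet, \emph{An $L_\infty$ algebra structure on polyvector fields},
arXiv:0805.3363.

\bibitem[Tam02]{Tam02}
D.~Tamarkin, \emph{Deformations of chiral algebras}, Proc. ICM (Beijing, 2002),
Vol. II.

\bibitem[WW24]{WW24}
M.~Wang, B.~R.~Williams, \emph{On the renormalization and quantization of
topological-holomorphic field theories}, arXiv:2407.08667.

\bibitem[Wil15]{Wil15}
T.~Willwacher, \emph{The oriented graph complexes}, Comm. Math. Phys. 334 (2015).

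\end{thebibliography}

\end{document}
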